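\documentclass[a4paper,11pt,reqno]{amsart}

\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{esint}

\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\Pol}{\mathcal{P}}
\newcommand{\Hom}{\mathcal{H}}
\newcommand{\ah}{a_{\mathrm{hom}}}
\newcommand{\en}[1]{\left\langle #1\right\rangle}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Exc}{Exc}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title[Liouville theorems of all orders]{Liouville theorems of all orders for stationary and ergodic parabolic systems}
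\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a uniformly parabolic system in divergence form whose coefficients are stationary and ergodic in space and time. It is proved that, almost surely, every nonzero ancient solution of polynomial growth is asymptotic to a nonzero homogeneous caloric polynomial of the homogenized system, and that every such polynomial occurs. This yields the Liouville theorem of every order, under the optimal growth condition, and a large-scale $C^{k,1}$-estimate for every $k$. No mixing assumption is made. The same results are obtained for elliptic systems.
\end{abstract}

\maketitle

\section{Introduction and main results}

The subject of this paper is the large-scale behavior of solutions to the parabolic system
\begin{equation}\label{eq}
\partial_tu=\nabla\cdot a\nabla u
\end{equation}
with a random coefficient field $a$. Here $d,N\geq1$, the function $u(x,t)$ takes values in $\R^N$, its spatial gradient takes values in $\M:=\R^{N\times d}$, and $a(x,t)$ is a linear map of $\M$, not necessarily symmetric. The ensemble is a Borel probability measure $\PP$ on a space $\Omega\subset L^1_{\mathrm{loc}}(\R^{d+1})$ of coefficient fields, with expectation $\en{\cdot}$. Three assumptions are made. The ensemble is \emph{stationary}:
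\begin{equation}\label{stationary}
\PP\ \text{is invariant under}\ a\mapsto a(\cdot+x,\cdot+t)\ \text{for all}\ (x,t)\in\R^{d+1}.
\end{equation}
It is \emph{ergodic}:
\begin{equation}\label{ergodic}
\text{every event invariant under all of these translations has probability}\ 0\ \text{or}\ 1.
\end{equation}
And it is \emph{uniformly elliptic}: for some $\lambda\in(0,1]$, every $a\in\Omega$ satisfies, almost everywhere,
\begin{equation}\label{elliptic}
|a\xi|\leq|\xi|\quad\text{and}\quad \xi\cdot a\xi\geq\lambda|\xi|^2\qquad\text{for all}\ \xi\in\M.
\end{equation}
Under these assumptions \eqref{eq} homogenizes to a system with constant coefficients $\ah$, whose definition is recalled in Lemma~\ref{corrector}. The convergence can be arbitrarily slow.

For $y\in\R^d$ and $r>0$, let
\[
\C_r(y):=B_r(y)\times(-r^2,0]\quad\text{and}\quad\norm{u}_{y,r}:=\Big(\fint_{\C_r(y)}|u|^2\Big)^{\frac12},
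\]
where $y$ is omitted if it is the origin. A function $u\in L^2(\C_R)$ is \emph{$a$-caloric in $\C_R$} if $\nabla u\in L^2(\C_r)$ for all $r<R$ and \eqref{eq} holds in the sense of distributions. It is an \emph{ancient solution} if this is the case for every $R$.

Bella, Chiarini and Fehrman \cite[Theorem~1]{BCF} proved a first-order Liouville theorem in this setting. Almost surely, an ancient solution with $\norm{u}_R=o(R^{1+\alpha})$ for some $\alpha\in(0,1)$ has the form $c+\xi x+\phi_\xi$, where $\phi_\xi$ is the corrector. They record as an open question whether Liouville theorems and regularity estimates of higher order hold without a quantification of ergodicity. The purpose of this paper is to prove that they do, at every order and up to the endpoint exponent.

Let $\Pol_k$ be the space of $\R^N$-valued polynomials in $x$ of degree at most $k$, and let $\Hom_k\subset\Pol_k$ consist of those that are homogeneous of degree $k$. For a constant coefficient $b$ and a polynomial $p$, the $b$-caloric polynomial that equals $p$ at time zero is
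\[
p^b(x,t):=\sum_{n\geq0}\frac{t^n}{n!}(\nabla\cdot b\nabla)^np(x),\qquad\text{and}\qquad \bar p:=p^{\ah}.
\]
Thus the functions $\bar h$, for $h\in\Hom_k$, are the $\ah$-caloric polynomials that are parabolically homogeneous of degree $k$. Finally, let
\[
\A_k:=\big\{u\ \text{an ancient solution}\;:\;\norm{u}_R=O(R^k)\ \text{as}\ R\to\infty\big\}.
\]
By convention, spaces with a negative index are trivial. The main result is the following.

\begin{theorem}\label{liouville}
Assume \eqref{stationary}, \eqref{ergodic} and \eqref{elliptic}. For almost every $a$, the following holds for every integer $k\geq0$.
\begin{enumerate}
\item[(i)] If $u$ is an ancient solution with
\begin{equation}\label{growth}
\liminf_{R\to\infty}R^{-(k+1)}\norm{u}_R=0,
\end{equation}
then $u\in\A_k$, and there is a unique $h\in\Hom_k$ such that
\begin{equation}\label{asymptotics}
\lim_{R\to\infty}R^{-k}\norm{u-\bar h}_R=0.
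\end{equation}
Moreover, $h=0$ if and only if $u\in\A_{k-1}$.
\item[(ii)] For every $h\in\Hom_k$ there is an ancient solution $u$ satisfying \eqref{asymptotics}.
\end{enumerate}
In particular, $\dim\A_k=N\binom{d+k}{d}$.
\end{theorem}

By (ii) with $k+1$ in place of $k$, condition \eqref{growth} cannot be relaxed to $\norm{u}_R=O(R^{k+1})$. For $k=1$ the space $\A_1$ consists of the functions $c+\xi x+\phi_\xi$, so the theorem extends \cite[Theorem~1]{BCF} to all solutions of growth $o(R^2)$. For scalar equations, the De Giorgi--Nash estimate turns \eqref{asymptotics} into the pointwise expansion $u=\bar h+o((|x|+|t|^{1/2})^k)$ at infinity.

The local counterpart of Theorem~\ref{liouville} is a large-scale $C^{k,1}$-estimate with a deterministic constant.

\begin{theorem}\label{regularity}
Assume \eqref{stationary}, \eqref{ergodic} and \eqref{elliptic}, and let $k\geq0$. There exist $C=C(d,N,\lambda,k)$ and, for almost every $a$, a finite radius $r_*=r_*(k,a)$ with the following property. If $R\geq r_*$ and $u$ is $a$-caloric in $\C_R$, then there is $v\in\A_k$ such that
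\begin{equation}\label{Ck1}
\norm{u-v}_r\leq C\Big(\frac rR\Big)^{k+1}\norm{u}_R\qquad\text{for all}\ r\in[r_*,R].
\end{equation}
\end{theorem}

The exponent is the same as for the heat equation. In terms of the excess $\Exc_k(u;r):=\inf_{v\in\A_k}\norm{\nabla u-\nabla v}_r^2$, the inequalities \eqref{caccioppoli} and \eqref{poincare} below turn \eqref{Ck1} into
\[
\Exc_k(u;r)\leq C\Big(\frac rR\Big)^{2k}\Exc_k(u;R)\qquad\text{for}\ r_*\leq r\leq R.
\]
For $k=1$ this is the excess decay of \cite[Proposition~4]{BCF} at the exponent $\alpha=1$ excluded there. Both theorems have elliptic versions.

\begin{corollary}\label{ellipticcase}
Assume in addition that the coefficient fields do not depend on time. Then statements {\rm(i)} and {\rm(ii)} of Theorem~\ref{liouville}, and Theorem~\ref{regularity}, hold for solutions of $\nabla\cdot a\nabla u=0$, with cylinders replaced by balls, $\A_k$ by its subspace of time-independent functions, and $\Hom_k$ by its subspace of $\ah$-harmonic polynomials. In particular, almost surely, the entire $a$-harmonic functions of growth $O(R^k)$ form a space of the same dimension as the $\ah$-harmonic polynomials of degree at most $k$.
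\end{corollary}

These statements do not follow from the convergence of the rescaled operators. To see this, let $d=2$ and $N=1$, and use polar coordinates $(\rho,\vartheta)$. Take a smooth function $g$ of $s=\log\rho$ that vanishes for $s\leq0$ and satisfies $|g'|+|g''|\leq\frac1{10}$, with $g\to\infty$ and $|g'|+|g''|\to0$ as $s\to\infty$. Let $a$ have the eigenvalue $1$ in the radial direction and $\frac14((2-g')^2-g'')$ in the angular direction. Then $a$ tends to the identity at infinity. But the $a$-harmonic function $\rho^2e^{-g(\log\rho)}\cos2\vartheta$ has growth $o(R^2)$, and is not $O(R^{\alpha})$ for any $\alpha<2$. The proof must therefore use stationarity in a way that goes beyond the ergodic theorem. This is done twice, in Propositions~\ref{square} and~\ref{convergence}.

The starting point is the corrector. The next lemma is contained in \cite[Lemma~2]{BCF}, where the proof is written for $N=1$.

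\begin{lemma}\label{corrector}
Assume \eqref{stationary}, \eqref{ergodic} and \eqref{elliptic}. There are fields $\phi_\xi\in L^2_{\mathrm{loc}}(\R^{d+1};\R^N)$, depending linearly on $\xi\in\M$, such that $\nabla\phi_\xi$ is stationary, has a finite second moment and mean zero, and almost surely
\[
\partial_t\phi_\xi=\nabla\cdot a(\xi+\nabla\phi_\xi)\quad\text{in}\ \R^{d+1}.
\]
The homogenized coefficient $\ah\xi:=\en{a(\xi+\nabla\phi_\xi)}$ satisfies $|\ah\xi|\leq\lambda^{-1}|\xi|$ and $\xi\cdot\ah\xi\geq\lambda|\xi|^2$.
\end{lemma}

The distance between $a$ and $\ah$ on scale $r$ tends to zero, but with no rate. The first observation is that a rate reappears when $a$ is compared, on each scale, with a constant coefficient adapted to that scale. Call a constant coefficient $b$ \emph{admissible} if $|b\xi|\leq2\lambda^{-1}|\xi|$ and $\xi\cdot b\xi\geq\frac\lambda2|\xi|^2$ for all $\xi\in\M$. Let $\{e_\mu\}$ be the canonical basis of $\M$. The field $a$ is said to be \emph{$\beta$-close} to an admissible $b$ on $\C_r$ if, for each $\mu$, there are functions $\varphi_\mu:\C_r\to\R^N$ and $\zeta_\mu:\C_r\to\M$, square integrable together with their spatial gradients, such that $q_\mu:=a(e_\mu+\nabla\varphi_\mu)$ satisfies
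\begin{equation}\label{close1}
\partial_t\varphi_\mu=\nabla\cdot q_\mu\quad\text{and}\quad q_\mu-be_\mu=r^{-2}\zeta_\mu+(\partial_t-\Delta)\zeta_\mu\quad\text{in}\ \C_r,
\end{equation}
and such that
\begin{equation}\label{close2}
r^{-1}\norm{\varphi_\mu}_r+r^{-2}\norm{\zeta_\mu}_r+r^{-1}\norm{\nabla\zeta_\mu}_r\leq\beta.
\end{equation}
This notion is invariant under parabolic rescaling. The single field $\zeta_\mu$ takes the place of the three flux correctors of \cite{BCF}.

\begin{proposition}\label{square}
Assume \eqref{stationary}, \eqref{ergodic} and \eqref{elliptic}. For almost every $a$ there are admissible coefficients $b_j\to\ah$ and numbers $\beta_j\geq0$ with $\sum_j\beta_j^2<\infty$ such that, for all large $j$, the field $a$ is $\beta_j$-close to $b_j$ on $\C_{2^j}$ and $|b_{j+1}-b_j|\leq\beta_j$.
\end{proposition}

The second step is deterministic. It concerns the provisional spaces
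\[
\V_m:=\big\{u\ \text{an ancient solution}\;:\;\norm{u}_R=O(R^{m+\frac12})\ \text{as}\ R\to\infty\big\}.
\]
For a polynomial $p$, let $|p|_{y,r}:=\sum_\alpha r^{|\alpha|}|\partial^\alpha p(y)|$ and $|p|_r:=|p|_{0,r}$. A \emph{chart} of order $k$ at $(y,r)$, with error $\gamma$ and admissible coefficient $b$, is a linear map $E:\Pol_k\to\V_k$ such that
\begin{equation}\label{chart}
E\Pol_m\subset\V_m\ \ \text{for all}\ m\leq k,\qquad\text{and}\qquad\norm{Ep-p^b}_{y,r}\leq\gamma|p|_{y,r}\ \ \text{for all}\ p\in\Pol_k.
\end{equation}

\begin{proposition}\label{spaces}
Let $a$ satisfy \eqref{elliptic} and the conclusion of Proposition~\ref{square}, and let $k\geq0$. There are $C=C(d,N,\lambda,k)$ and $r_0<\infty$ such that the following holds for all $m\leq k$.
\begin{enumerate}
\item[(a)] $\dim\V_m=\dim\Pol_m$, and $\norm{\cdot}_{r_0}$ is a norm on $\V_m$.
\item[(b)] If $r_0\leq r\leq R$ and $u$ is $a$-caloric in $\C_R$, then
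\[
\inf_{v\in\V_m}\norm{u-v}_r\leq C\Big(\frac rR\Big)^{m+\frac34}\norm{u}_R.
\]
\item[(c)] There are charts of order $k$ at $(0,2^j)$, $j\geq0$, whose errors are square summable and whose coefficients converge to $\ah$.
\end{enumerate}
\end{proposition}

Parts (a) and (b) only use that $\beta_j\to0$, and they leave room for logarithmic corrections as in the example above. Part (c) implies that the leading coefficient of a solution in $\V_k$ changes from one dyadic scale to the next by a relative amount that is square summable. Since these changes need not be summable, a cancellation is required. It is provided by the third step.

\begin{proposition}\label{convergence}
Assume \eqref{stationary}, \eqref{ergodic} and \eqref{elliptic}. For almost every $a$ and every $k\geq0$, there is a surjective linear map $\Lambda_k:\V_k\to\Hom_k$ with kernel $\V_{k-1}$ such that
\[
\lim_{R\to\infty}R^{-k}\norm{u-\overline{\Lambda_ku}}_R=0\qquad\text{for all}\ u\in\V_k.
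\]
\end{proposition}

The proof is by induction on $k$. Once $\Lambda_{k-1}$ is known, a solution $u\in\V_k$ has an intrinsic derivative of order $k-1$ near each point and on each large scale, obtained by applying $\Lambda_{k-1}$ to a local approximation of $u$ in $\V_{k-1}$. The leading coefficient of $u$ is essentially the gradient of this quantity with respect to the base point. Its changes on different scales are therefore almost orthogonal as functions of the base point, and they are controlled by the following maximal inequality. Stationarity then transfers the conclusion from most base points to the origin.

\begin{lemma}\label{maximal}
Let $(g_j)_{j\in\mathbb Z}$ be functions in $C_c^\infty(\R^d)$, only finitely many of them nonzero, with
\[
2^{-j}\norm{g_j}_{L^2}+\norm{\nabla g_j}_{L^2}+2^j\norm{\nabla^2g_j}_{L^2}\leq\kappa_j.
\]
Then
\[
\int_{\R^d}\sup_n\Big|\sum_{j\geq n}\nabla g_j\Big|^2\leq C(d)\sum_j\kappa_j^2.
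\]
\end{lemma}

For periodic elliptic equations, the solutions of polynomial growth were classified by Avellaneda and Lin \cite{AL}. In random environments, the question of their dimension was raised by Benjamini, Duminil-Copin, Kozma and Yadin \cite{BDKY}. Armstrong and Smart \cite{AS} proved a large-scale Lipschitz estimate under a finite range of dependence. Gloria, Neukamm and Otto \cite{GNO} obtained the $C^{1,\alpha}$-estimate and the first-order Liouville theorem for elliptic systems under stationarity and ergodicity alone, see also \cite[Theorem~1.21]{AK}. The work \cite{BCF} is the parabolic counterpart of \cite{GNO}.

The known results of higher order in stochastic homogenization all assume a rate. Fischer and Otto \cite{FO} proved elliptic $C^{k,\alpha}$-estimates and Liouville theorems of every order under the Dini condition $\sum_j\varepsilon_{2^j}<\infty$, where $\varepsilon_r$ is the modulus of sublinearity of the corrector and the flux corrector. Armstrong, Kuusi and Mourrat \cite[Chapter~3]{AKM} developed a $C^{k,1}$-theory under a finite range of dependence. Under the same assumption, Armstrong, Bordas and Mourrat \cite[Theorem~1.2]{ABM} proved the statements of Theorems~\ref{liouville} and~\ref{regularity} for scalar parabolic equations, with an algebraic rate in \eqref{asymptotics} and moment bounds on $r_*$. The recent papers \cite{GX,Lau,PWX} on time-dependent coefficients are concerned with quantitative estimates under mixing assumptions. The present results remove the rate from the hypotheses of \cite{FO} and \cite{ABM}, and in return give no rate in the conclusions. They appear to be new already for scalar elliptic equations and $k=2$.

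Several ideas are borrowed. The construction of solutions of polynomial growth by a three-circles type iteration, as in parts (a) and (b) of Proposition~\ref{spaces}, is familiar from the study of asymptotically conic operators and manifolds, see Lin \cite{Lin}, Xu \cite{Xu} and Huang \cite{Huang}. Proposition~\ref{square} is a stationary and parabolic version of the square function estimate of Dorronsoro \cite{Dor}. The proof of Proposition~\ref{convergence} is modeled on the differentiability theorem of Stein and Zygmund \cite{SZ} and on the stopping-time constructions of David and Semmes \cite{DS}, combined with the transference principle of Calder\'on \cite{Cal}. Lemma~\ref{maximal} is a standard inequality of Cotlar type. The comparison of caloric and harmonic functions through $\partial_t$, used for Corollary~\ref{ellipticcase}, appears in Colding and Minicozzi \cite{CM}.

The remaining sections take up the statements in the order in which they were listed. Section~\ref{s_main} deduces Theorems~\ref{liouville} and~\ref{regularity} and Corollary~\ref{ellipticcase} from the three propositions. Sections~\ref{s_corrector} to~\ref{s_maximal} prove Lemma~\ref{corrector}, Propositions~\ref{square}, \ref{spaces} and~\ref{convergence}, and Lemma~\ref{maximal}. Constants denoted by $C$ or implicit in $\lesssim$ and $\simeq$ depend only on $d$, $N$, $\lambda$ and $k$. Repeated indices $\mu$ and $i$ in products are summed.

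The following standard facts are used throughout. An $a$-caloric function in $\C_r$ satisfies the Caccioppoli inequality \cite[Lemma~5]{BCF}
\begin{equation}\label{caccioppoli}
\norm{\nabla u}_{r/2}\lesssim r^{-1}\norm{u}_r.
\end{equation}
By the Aubin--Lions lemma, a sequence of caloric functions that is bounded in $L^2(\C_r)$ is therefore precompact in $L^2(\C_{r/2})$, even if the coefficient fields vary subject to \eqref{elliptic}. If $\partial_tw=\nabla\cdot q$ in $\C_r$, then the parabolic Poincar\'e inequality gives
\begin{equation}\label{poincare}
\inf_{c\in\R^N}\norm{w-c}_r\lesssim r\big(\norm{\nabla w}_r+\norm{q}_r\big).
\end{equation}
For $p,p'\in\Pol_k$ and admissible $b,b'$, scaling and the equivalence of norms in finite dimensions give
\begin{equation}\label{polynomials}
\norm{p^b}_{y,r}\simeq|p|_{y,r},\qquad\norm{p^b-p^{b'}}_{y,r}\lesssim|b-b'|\,|p|_{y,r},\qquad|p-p'|_{y,r}\lesssim\norm{p^b-(p')^{b'}}_{y,r}.
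\end{equation}
Lastly, for $p\in\Pol_m$, let $[p]_m\in\Hom_m$ be its part of degree $m$, which is unchanged when $p$ is translated. With the norm $|h|:=|h|_1$ on $\Hom_m$, one has $r^m|[p]_m|\leq|p|_{y,r}$ and $|h(\cdot-y)|_{y,r}=r^m|h|$.

\section{The proofs of Theorems \ref{liouville} and \ref{regularity} and Corollary \ref{ellipticcase}}\label{s_main}

In this section $a$ is a fixed field for which the conclusions of Propositions~\ref{square} and~\ref{convergence} hold. Proposition~\ref{convergence} shows that $\V_m\subset\A_m$. Hence $\V_m=\A_m$ for every $m$.

\subsection{The Liouville theorem}
Let $u$ satisfy \eqref{growth}, and apply Proposition~\ref{spaces} with order $k+1$. Letting $R\to\infty$ along a suitable sequence in part (b) shows that, for each $r\geq r_0$, the function $u$ agrees on $\C_r$ with an element of the finite-dimensional space $\V_{k+1}$. By part (a), this element does not depend on $r$. So $u\in\V_{k+1}$. Now
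\[
\norm{\overline{\Lambda_{k+1}u}}_1=\lim_{R\to\infty}R^{-(k+1)}\norm{u}_R=0,
\]
and hence $u\in\V_k=\A_k$. Uniqueness of $h$ in \eqref{asymptotics} is clear. The other assertions of Theorem~\ref{liouville} follow from Proposition~\ref{convergence} with $h=\Lambda_ku$, and from $\dim\Pol_k=N\binom{d+k}{d}$.

To identify $\A_1$, note that \eqref{poincare} and the ergodic theorem give $\inf_c\norm{\xi x+\phi_\xi-c}_R=O(R)$ almost surely. Summing over dyadic radii shows that $\xi x+\phi_\xi\in\A_1$. The averages of its gradient over $\C_R$ converge to $\xi$. So the functions $c+\xi x+\phi_\xi$ form a space of dimension $N(d+1)$, which must be $\A_1$.

\subsection{The regularity estimate}
For each $m$, choose a linear right inverse $h\mapsto u_h$ of $\Lambda_m$, and extend these maps to a linear map $p\mapsto u_p$ on all polynomials. By Proposition~\ref{convergence}, it sends $\Pol_m$ bijectively onto $\A_m$, and
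\begin{equation}\label{up}
\lim_{r\to\infty}\ \sup_{0\neq p\in\Pol_{k+1}}\frac{\norm{u_p-\bar p}_r}{|p|_r}=0.
\end{equation}
Let $r_0$ be given by Proposition~\ref{spaces} with order $k+1$. By \eqref{polynomials} and \eqref{up}, there is $r_*\geq r_0$ such that
\begin{equation}\label{upnorm}
\norm{u_p}_r\simeq|p|_r\qquad\text{for all}\ p\in\Pol_{k+1}\ \text{and}\ r\geq r_*.
\end{equation}

Let $R\geq r_*$ and let $u$ be $a$-caloric in $\C_R$ with $\norm{u}_R=1$. Set $\rho_j:=2^{-j}R$, and let $n$ be the largest index with $\rho_n\geq r_*$. Part (b) of Proposition~\ref{spaces} provides $p_0=0$ and $p_1,\dots,p_n\in\Pol_{k+1}$ with
\[
\norm{u-u_{p_j}}_{\rho_j}\lesssim2^{-j(k+\frac74)}.
\]
By \eqref{upnorm}, $|p_{j+1}-p_j|_{\rho_j}\lesssim2^{-j(k+\frac74)}$. Therefore
\[
|p_n-p_j|_{\rho_j}\leq\sum_{l=j}^{n-1}2^{(l-j)(k+1)}|p_{l+1}-p_l|_{\rho_l}\lesssim2^{-j(k+\frac74)}.
\]
Using \eqref{upnorm} again, it follows that $\norm{u-u_{p_n}}_r\lesssim(r/R)^{k+\frac74}$ for $r\in[r_*,R]$. The case $j=0$ gives $|p_n|_R\lesssim1$. Hence $h:=[p_n]_{k+1}$ satisfies
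\[
\norm{u_h}_r\lesssim r^{k+1}|h|\lesssim(r/R)^{k+1}\qquad\text{for}\ r\geq r_*.
\]
So $v:=u_{p_n-h}\in\A_k$ satisfies \eqref{Ck1}. This proves Theorem~\ref{regularity}.

\subsection{Time-independent coefficients}
Suppose that $a$ does not depend on time, and write $\mathcal L:=\nabla\cdot\ah\nabla$. The shifts $u\mapsto u(\cdot,\cdot-s)$, $s\geq0$, form a continuous semigroup on the finite-dimensional space $\A_m$. Its generator is $-\partial_t$, so $\partial_t\A_m\subset\A_m$. Let $u\in\A_m$. Differentiating the limit in Proposition~\ref{convergence} shows that $R^{2-m}(\partial_tu)(Rx,R^2t)$ converges to $\overline{\mathcal L\Lambda_mu}$ in the sense of distributions in the interior of $\C_1$. On the other hand, if $\partial_tu\in\A_n\setminus\A_{n-1}$, then $R^{-n}(\partial_tu)(Rx,R^2t)$ has a nonzero limit. This forces $n\leq m-2$. Thus
\begin{equation}\label{timederivative}
\partial_t\A_m\subset\A_{m-2}\qquad\text{and}\qquad\Lambda_{m-2}\partial_t=\mathcal L\Lambda_m\ \ \text{on}\ \A_m.
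\end{equation}

The map $\mathcal L:\Hom_m\to\Hom_{m-2}$ is onto. Indeed, its adjoint for the inner product $\sum_\alpha\frac1{\alpha!}\partial^\alpha p(0)\cdot\partial^\alpha p'(0)$ is multiplication by the transpose of the symbol of $\mathcal L$. This symbol is an invertible matrix at every $x\neq0$, so the adjoint is injective. By compactness of the set of admissible coefficients, $\mathcal L$ has a right inverse of norm at most $C$ for $m\leq k$.

It follows that the map $p\mapsto u_p$ of the previous subsection can be chosen so that
\begin{equation}\label{intertwine}
\partial_tu_p=u_{\mathcal Lp}.
\end{equation}
Suppose that this has been done on $\Pol_{m-1}$. For $h$ in a basis of $\Hom_m$, take $u\in\A_m$ with $\Lambda_mu=h$. By \eqref{timederivative}, the function $\partial_tu-u_{\mathcal Lh}$ lies in $\A_{m-3}$. So it equals $u_{\mathcal Lp'}=\partial_tu_{p'}$ for some $p'\in\Pol_{m-1}$, and one sets $u_h:=u-u_{p'}$.

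By \eqref{intertwine}, $u_p$ is independent of time if and only if $\mathcal Lp=0$. This gives the elliptic version of Theorem~\ref{liouville} and the statement on dimensions.

For the elliptic version of Theorem~\ref{regularity}, let $u$ be $a$-harmonic in $B_R$, and let $v=u_p$ with $p\in\Pol_k$ satisfy \eqref{Ck1}. Set $\pi:=\mathcal Lp$, so that $\partial_t(u_p-u)=u_\pi$. Fix a nonzero smooth function $\eta\geq0$ with compact support in the interior of $\C_1$, and let $\eta_*$ be its rescaling to $\C_{r_*}$. If $r_*$ was chosen large enough in \eqref{up}, then
\[
|\pi|_{r_*}^2\lesssim\fint_{\C_{r_*}}\eta_*\bar\pi\cdot u_\pi=\fint_{\C_{r_*}}\partial_t(\eta_*\bar\pi)\cdot(u-u_p)\lesssim r_*^{-2}|\pi|_{r_*}\norm{u-u_p}_{r_*}.
\]
Hence there is $p'\in\Pol_k$ with $\mathcal Lp'=\pi$ and $|p'|_{r_*}\lesssim r_*^2|\pi|_{r_*}\lesssim(r_*/R)^{k+1}\norm{u}_R$. For $r\geq r_*$,
\[
\norm{u_{p'}}_r\lesssim(r/r_*)^k|p'|_{r_*}\lesssim(r/R)^{k+1}\norm{u}_R.
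\]
So the time-independent solution $u_{p-p'}$ also satisfies \eqref{Ck1}. This proves Corollary~\ref{ellipticcase}.

\section{The proof of Lemma \ref{corrector}}\label{s_corrector}

The short argument is recalled in order to cover systems. Let $D_0$ and $D=(D_1,\dots,D_d)$ be the generators of the translations in time and space on $L^2(\Omega)$, as in \cite{PV}. For $\epsilon>0$, the Lax--Milgram theorem gives $\phi^\epsilon$ in their common domain such that, for all $f$ in this domain,
\[
\epsilon\en{\phi^\epsilon\cdot f+D_0\phi^\epsilon\cdot D_0f}+\en{D_0\phi^\epsilon\cdot f}+\en{Df\cdot a(\xi+D\phi^\epsilon)}=0.
\]
Since $D_0$ is antisymmetric, the choice $f=\phi^\epsilon$ yields
\begin{equation}\label{energy}
\lambda\en{|\xi+D\phi^\epsilon|^2}+\epsilon\en{|\phi^\epsilon|^2+|D_0\phi^\epsilon|^2}\leq\xi\cdot\en{a(\xi+D\phi^\epsilon)}.
\end{equation}
So $\epsilon\phi^\epsilon$ and $\epsilon D_0\phi^\epsilon$ tend to zero in $L^2(\Omega)$. Along a subsequence, which can be taken independent of $\xi$ by linearity, $D\phi^\epsilon$ converges weakly to some $\Gamma$ with $\en{\Gamma}=0$.

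The stationary extension of $\phi^\epsilon$ solves $\partial_t\phi^\epsilon=\nabla\cdot a(\xi+\nabla\phi^\epsilon)-\epsilon\phi^\epsilon+\epsilon\partial_t^2\phi^\epsilon$. Taking the gradient and passing to the limit shows that, almost surely, the stationary extension of $\Gamma$ is curl-free and satisfies $\partial_t\Gamma=\nabla(\nabla\cdot a(\xi+\Gamma))$. These are the compatibility conditions for the existence of a distribution $\phi_\xi$ with $\nabla\phi_\xi=\Gamma$ and $\partial_t\phi_\xi=\nabla\cdot a(\xi+\Gamma)$. Applying \eqref{poincare} to its mollifications shows that $\phi_\xi\in L^2_{\mathrm{loc}}$.

Finally, \eqref{energy} gives $\lambda\en{|\xi+\Gamma|^2}\leq\xi\cdot\ah\xi$. By Jensen's inequality, both $|\xi|^2$ and $|\ah\xi|^2$ are at most $\en{|\xi+\Gamma|^2}$. The bounds on $\ah$ follow.

\section{The proof of Proposition \ref{square}}

Define stationary fields $F$ and $Q$, with values in the linear maps of $\M$, by $F\xi:=\xi+\nabla\phi_\xi$ and $Q:=aF$. Let $f:=(F,Q)$, and write $(f)_r:=\fint_{\C_r}f$. The multiparameter ergodic theorem, applied to the increasing convex sets $\C_{2^j}$ (see \cite[Section~6.2]{Kre}), gives almost surely
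\begin{equation}\label{averages}
(F)_{2^j}\to I\qquad\text{and}\qquad(Q)_{2^j}\to\ah.
\end{equation}

\subsection{A square function}
Let $P_r:=(1+r^2(\partial_t-\Delta))^{-1}$. This is the convolution with the probability density
\[
r^{-2}e^{-t/r^2}(4\pi t)^{-\frac d2}e^{-|x|^2/4t}\,\mathbf 1_{\{t>0\}},
\]
which decays exponentially and has an integrable spatial gradient. The operator $P_r$ acts on tempered distributions, in particular on almost every realization of $f$, and commutes with derivatives. Set
\[
\sigma(r):=\norm{P_rf-(f)_r}_r+r\norm{\nabla P_rf}_r+|(f)_{2r}-(f)_r|.
\]
It will be shown that
\begin{equation}\label{squarefunction}
\Big\langle\sum_{j\geq0}\sigma(2^j)^2\Big\rangle\lesssim\en{|f|^2}.
\end{equation}

By the spectral theorem there is a measure $\nu$ on $\R^d\times\R$, of total mass $\en{|f|^2}$, such that for every integrable kernel $\psi$,
\[
\Big\langle\Big|\int\psi f\Big|^2\Big\rangle=\int\Big|\int\psi(x,t)e^{\mathrm i(\omega\cdot x+\tau t)}\dd x\dd t\Big|^2\dd\nu(\omega,\tau).
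\]
Let $s:=r(|\omega|+|\tau|^{\frac12})$. The multiplier $m_r:=(1+r^2(\mathrm i\tau+|\omega|^2))^{-1}$ of $P_r$ satisfies $|m_r|\lesssim(1+s^2)^{-1}$, and $|m_r-1|\lesssim s$ for $s\leq1$. The multiplier $\chi_r:=\fint_{\C_r}e^{\mathrm i(\omega\cdot x+\tau t)}$ of the average satisfies $|\chi_r-1|\lesssim s$ for $s\leq1$. It also satisfies $|\chi_r|\lesssim s^{-1}$ for $s\geq1$, because the Fourier transforms of the indicator functions of a ball and of an interval decay at least like the inverse of the frequency. Hence, uniformly in $(x,t)\in\C_r$,
\[
|e^{\mathrm i(\omega\cdot x+\tau t)}m_r-\chi_r|+r|\omega||m_r|+|\chi_{2r}-\chi_r|\lesssim\min\{s,s^{-1}\}.
\]
Therefore $\en{\sigma(r)^2}\lesssim\int\min\{s,s^{-1}\}^2\dd\nu$. The sum of $\min\{s,s^{-1}\}^2$ over dyadic $r$ is bounded uniformly in $(\omega,\tau)$, which proves \eqref{squarefunction}.

\subsection{The local correctors}
Let $r=2^j$. By \eqref{averages}, for large $j$ the map $(F)_r$ is invertible with $|(F)_r^{-1}|\leq2$, and
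\[
b_j:=(Q)_r(F)_r^{-1}
\]
is admissible. Moreover, $b_j\to\ah$ and $|b_{j+1}-b_j|\lesssim\sigma(r)$.

Fix $\mu$ and let $\xi:=(F)_r^{-1}e_\mu$. For a constant $c$ to be chosen, define
\[
\varphi_\mu:=\xi x+\phi_\xi-e_\mu x-c\qquad\text{and}\qquad\zeta_\mu:=r^2\big(P_rQ-(Q)_r\big)\xi.
\]
Then $q_\mu=a(e_\mu+\nabla\varphi_\mu)=Q\xi$ and $(Q)_r\xi=b_je_\mu$. So \eqref{close1} follows from the corrector equation and the definition of $P_r$. The two terms of \eqref{close2} that involve $\zeta_\mu$ are at most $C\sigma(r)$.

To estimate $\varphi_\mu$, let
\[
\Psi:=\xi x+\phi_\xi-r^2\nabla\cdot P_r(Q\xi-F\xi).
\]
Since $F\xi$ is the gradient of $\xi x+\phi_\xi$, the corrector equation gives
\[
\nabla(\nabla\cdot Q\xi)=\partial_tF\xi,\qquad\nabla(\nabla\cdot F\xi)=\Delta F\xi,\qquad\nabla\cdot\partial_tF\xi=\Delta(\nabla\cdot Q\xi).
\]
Consequently,
\begin{align*}
\nabla\Psi&=F\xi-r^2(\partial_t-\Delta)P_rF\xi=P_rF\xi,\\
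\partial_t\Psi&=\nabla\cdot\big(Q\xi-r^2(\partial_t-\Delta)P_rQ\xi\big)=\nabla\cdot P_rQ\xi.
\end{align*}
Thus $w:=\Psi-e_\mu x$ satisfies $\nabla w=(P_rF-(F)_r)\xi$ and $\partial_tw=\nabla\cdot(P_rQ-(Q)_r)\xi$. By \eqref{poincare}, the constant $c$ can be chosen so that $\norm{w-c}_r\lesssim r\sigma(r)$. Then
\[
\norm{\varphi_\mu}_r\leq\norm{w-c}_r+Cr^2\norm{\nabla P_rf}_r\lesssim r\sigma(r).
\]
In view of \eqref{squarefunction}, the proposition holds with $\beta_j:=C\sigma(2^j)$.

\section{The proof of Proposition \ref{spaces}}

The proof rests on two comparisons between $a$-caloric functions and $b$-caloric polynomials. The first applies only to polynomials, but it is linear in $\beta$, which is what preserves square summability. The second applies to all solutions and is only qualitative.

\subsection{From polynomials to solutions}

\begin{lemma}\label{lift}
If $a$ is $\beta$-close to $b$ on $\C_r$, then there is a linear map $S$ from $\Pol_k$ to the $a$-caloric functions in $\C_r$ such that $\norm{Sp-p^b}_r\lesssim\beta|p|_r$.
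\end{lemma}

\begin{proof}
By scaling, let $r=1$. Write $L:=\partial_t-\nabla\cdot a\nabla$, $v:=p^b$ and $\nabla v=v_\mu e_\mu$, so that $\partial_tv=(be_\mu)\nabla v_\mu$. Since $a\nabla(v+v_\mu\varphi_\mu)=v_\mu q_\mu+a(\varphi_\mu\otimes\nabla v_\mu)$, the first equation in \eqref{close1} gives
\[
L(v+v_\mu\varphi_\mu)=-(q_\mu-be_\mu)\nabla v_\mu+\varphi_\mu\partial_tv_\mu-\nabla\cdot a(\varphi_\mu\otimes\nabla v_\mu).
\]
For $z:=\zeta_\mu\nabla v_\mu$, the second equation in \eqref{close1} gives
\[
Lz=(q_\mu-be_\mu)\nabla v_\mu-z+\zeta_\mu(\partial_t-\Delta)\nabla v_\mu-2\partial_i\zeta_\mu\nabla\partial_iv_\mu+\nabla\cdot(\nabla z-a\nabla z).
\]
The first terms cancel in the sum. By \eqref{close2}, the function $\tilde v:=v+v_\mu\varphi_\mu+z$ therefore satisfies
\[
L\tilde v=f_0+\nabla\cdot f_1\qquad\text{with}\qquad\norm{\tilde v-v}_1+\norm{f_0}_1+\norm{f_1}_1\lesssim\beta|p|_1.
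\]
Let $w$ solve $Lw=f_0+\nabla\cdot f_1$ in $\C_1$ with zero initial and lateral data. The energy estimate gives $\norm{w}_1\lesssim\beta|p|_1$. Set $Sp:=\tilde v-w$.
\end{proof}

\subsection{From solutions to polynomials}

\begin{lemma}\label{compactness}
For every $\theta\in(0,\frac14)$ there is $\delta=\delta(\theta,d,N,\lambda,k)>0$ with the following property. If $a$ is $\delta$-close to $b$ on $\C_r$, $u$ is $a$-caloric in $\C_r$ and $m\leq k$, then there is $p\in\Pol_m$ with
\[
\norm{u-p^b}_{\theta r}\leq C\theta^{m+1}\norm{u}_r\qquad\text{and}\qquad|p|_r\leq C\norm{u}_r.
\]
The constant $C$ does not depend on $\theta$.
\end{lemma}

\begin{proof}
Let $r=1$. Consider fields $a_n$ that are $\frac1n$-close to $b_n$ on $\C_1$, with associated functions $\varphi_{n,\mu}$ and $q_{n,\mu}$, and $a_n$-caloric functions $u_n$ with $\norm{u_n}_1=1$. By \eqref{caccioppoli} and compactness, along a subsequence, $b_n\to b$ and
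\[
u_n\to u,\qquad\nabla u_n\rightharpoonup\nabla u,\qquad a_n\nabla u_n\rightharpoonup q\qquad\text{in}\ L^2(\C_{1/2}).
\]
Apply \eqref{caccioppoli} also to $e_\mu x+\varphi_{n,\mu}$. Together with \eqref{close1} and \eqref{close2}, this gives $\varphi_{n,\mu}\to0$, $\nabla\varphi_{n,\mu}\rightharpoonup0$ and $q_{n,\mu}\rightharpoonup be_\mu$ in $L^2(\C_{1/2})$.

The limit flux $q$ is identified by the classical div-curl and monotonicity argument. For $\xi=\xi_\mu e_\mu$, the function $w_n:=u_n-\xi x-\xi_\mu\varphi_{n,\mu}$ is $a_n$-caloric. It converges strongly to $w:=u-\xi x$, and its flux converges weakly to $q-b\xi$. For a smooth $\eta\geq0$ with compact support in the interior of $\C_{1/2}$,
\[
0\leq\int\eta\,\nabla w_n\cdot a_n\nabla w_n=\int\tfrac12|w_n|^2\partial_t\eta-(w_n\otimes\nabla\eta)\cdot a_n\nabla w_n.
\]
The right side passes to the limit. Since $\partial_tw=\nabla\cdot(q-b\xi)$, the same identity for $w$ shows that this limit is $\int\eta\,\nabla w\cdot(q-b\xi)$. Hence, almost everywhere, $(\nabla u-\xi)\cdot(q-b\xi)\geq0$ for all $\xi$ in a countable dense set, and so for all $\xi\in\M$. Taking $\xi=\nabla u-s\xi'$ and letting $s\downarrow0$ gives $\xi'\cdot(q-b\nabla u)\geq0$ for all $\xi'$. Thus $q=b\nabla u$, and $u$ is $b$-caloric in $\C_{1/2}$.

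Let $p$ be the Taylor polynomial of degree $m$ of $u(\cdot,0)$ at the origin. Then $p^b$ is the Taylor polynomial of $u$ of parabolic degree $m$. Interior estimates for constant coefficients give $|p|_1\leq C_0$ and $\norm{u-p^b}_\theta\leq C_0\theta^{m+1}$, where $C_0=C_0(d,N,\lambda,k)$. So $\norm{u_n-p^{b_n}}_\theta\leq2C_0\theta^{m+1}$ for large $n$ in the subsequence. The lemma follows by contradiction, with $C=2C_0$.
\end{proof}

\subsection{The iteration}
Let $\theta=2^{-n}$ be small, to be fixed below in terms of $d,N,\lambda,k$, and let $R_j:=\theta^{-j}$. In the rest of this section, $C$ is independent of $\theta$, while $C_\theta$ may depend on it. Replace $b_j$ by $b_{nj}$ and $\beta_j$ by $\sum_{n(j-1)\leq l\leq nj}\beta_l$. After this relabeling, $\sum_j\beta_j^2<\infty$ and, for large $j$, the field $a$ is $\beta_j$-close to $b_j$ on $\C_{R_j}$ and $|b_j-b_{j-1}|\leq\beta_j$. Let $S_j$ be the corresponding map from Lemma~\ref{lift}.

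For a constant $A=A(\theta)\geq1$ to be chosen, set
\[
\gamma_j:=A\sum_{l\geq j}2^{j-l}\beta_l.
\]
Then $\sum_j\gamma_j^2<\infty$, $\gamma_j\geq A\beta_j$ and $\gamma_{j-1}\geq\frac12\gamma_j$. Once $\theta$ and $A$ are fixed, $j_1$ is taken so large that, for $j\geq j_1$, the above properties hold, Lemma~\ref{compactness} applies on $\C_{R_j}$, and $\gamma_j$ is as small as required below.

Fix $m\leq k$. Let $W_j:=\{p^{b_j}:p\in\Pol_m\}$, and let $\dist_j$ denote the distance with respect to $\norm{\cdot}_{R_j}$.

\textbf{Step 1.} Let $J\geq j_1$. It is claimed that every $u\in S_J\Pol_m$ satisfies
\begin{align}
\dist_j(u,W_j)&\leq\gamma_j\norm{u}_{R_j}&&\text{for}\ j_1\leq j\leq J,\label{flat}\\
\norm{u}_{R_j}&\leq\theta^{-m-\frac14}\norm{u}_{R_{j-1}}&&\text{for}\ j_1<j\leq J.\label{doubling}
\end{align}
For $j=J$, \eqref{flat} follows from Lemma~\ref{lift} if $A$ is large. That lemma also shows that $S_J$ is injective.

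Suppose that \eqref{flat} holds for some $j>j_1$, and let $p^{b_j}$ be the orthogonal projection of $u$ onto $W_j$. Then $|p|_{R_j}\simeq\norm{u}_{R_j}$. Since $|p|_{R_{j-1}}\geq\theta^m|p|_{R_j}$ and $\gamma_j$ is small,
\begin{equation}\label{lower}
\norm{u}_{R_{j-1}}\geq\norm{p^{b_j}}_{R_{j-1}}-\theta^{-\frac{d+2}2}\gamma_j\norm{u}_{R_j}\geq C^{-1}\theta^m\norm{u}_{R_j}.
\end{equation}
For small $\theta$, this implies \eqref{doubling}.

Next, $w:=u-S_jp$ is $a$-caloric in $\C_{R_j}$, and $\norm{w}_{R_j}\leq(\gamma_j+C\beta_j)\norm{u}_{R_j}$. Let $\tilde p\in\Pol_m$ be given by Lemma~\ref{compactness} for $w$, and write
\[
u-(p+\tilde p)^{b_{j-1}}=\big(w-\tilde p^{\,b_j}\big)+\big(S_jp-p^{b_j}\big)+\big((p+\tilde p)^{b_j}-(p+\tilde p)^{b_{j-1}}\big).
\]
Estimate the three terms by Lemma~\ref{compactness}, Lemma~\ref{lift} and \eqref{polynomials}, and then use \eqref{lower}. This gives
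\[
\dist_{j-1}(u,W_{j-1})\leq(C\theta^{m+1}\gamma_j+C_\theta\beta_j)\norm{u}_{R_j}\leq(C\theta\gamma_j+C_\theta\beta_j)\norm{u}_{R_{j-1}}.
\]
If $C\theta\leq\frac14$ and $A\geq4C_\theta$, the last factor in parentheses is at most $\frac12\gamma_j\leq\gamma_{j-1}$. The claim follows by downward induction on $j$.

\textbf{Step 2.} By \eqref{doubling}, $\norm{\cdot}_{R_{j_1}}$ is a norm on $S_J\Pol_m$. Choose an orthonormal basis for this norm. By \eqref{doubling} again, its elements are bounded in each $L^2(\C_R)$, uniformly in large $J$. Along a subsequence $J\to\infty$, they converge in every $L^2(\C_R)$ to ancient solutions, which are still orthonormal. Their span $V$ has the dimension of $\Pol_m$, and its elements satisfy \eqref{flat} for all $j\geq j_1$ and \eqref{doubling} for all $j>j_1$. In particular, $V\subset\V_m$.

By \eqref{flat} and $\gamma_j\leq\frac12$, the orthogonal projection from $V$ to $W_j$ in $L^2(\C_{R_j})$ reduces norms by at most a factor of two. The two spaces have the same dimension, so this projection is onto. Hence
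\begin{equation}\label{reverse}
\dist_j(p^{b_j},V)\lesssim\gamma_j|p|_{R_j}\qquad\text{for all}\ p\in\Pol_m\ \text{and}\ j\geq j_1.
\end{equation}

\textbf{Step 3.} Let $j>j_1$ and let $u$ be $a$-caloric in $\C_{R_j}$. By Lemma~\ref{compactness} and \eqref{reverse},
\[
\dist_{j-1}(u,V)\leq(C\theta^{m+1}+C_\theta\gamma_j)\norm{u}_{R_j}\leq\theta^{m+\frac34}\norm{u}_{R_j},
\]
provided that $\theta$ is small and $j_1$ is large. Subtracting an element of $V$ from $u$ replaces $\norm{u}_{R_j}$ by $\dist_j(u,V)$ on the right. Iteration now proves part (b), with $V$ in place of $\V_m$ and $r_0:=R_{j_1}$.

If $u\in\V_m$, then letting $R\to\infty$ in this estimate shows that $u$ agrees with an element of $V$ on each $\C_r$. This element does not depend on $r\geq r_0$, because $\norm{\cdot}_{r_0}$ is a norm on $V$. So $V=\V_m$, which proves (a) and (b).

For (c), let $j\geq j_1$. For $h\in\Hom_m$ with $m\leq k$, let $Eh$ be the orthogonal projection of $h^{b_j}$ onto $\V_m$ in $L^2(\C_{R_j})$, and extend $E$ linearly to $\Pol_k$. By \eqref{reverse}, this is a chart at $(0,R_j)$ with error $C\gamma_j$ and coefficient $b_j$. It is also a chart with error $C_\theta\gamma_j$ at $(0,r)$ for each of the $n$ dyadic radii $r\in(R_{j-1},R_j]$. For the finitely many remaining radii, take $E=0$. This completes the proof.

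\section{The proof of Proposition \ref{convergence}}

The space $\V_0$ contains the constants and has dimension $N$, so the statement holds for $k=0$. Let $k\geq1$, and assume that it holds almost surely for $k-1$. In this section all charts have order $k$, and $r_j:=2^j$. Only fields $a$ that satisfy the conclusion of Proposition~\ref{spaces} and the induction hypothesis are considered.

\subsection{Change of charts}
Let $E$ be a chart at $(y,r)$ whose error is at most a small constant $\gamma_*=\gamma_*(d,N,\lambda,k)$. By \eqref{polynomials}, $E$ is injective. By Proposition~\ref{spaces}(a), it then maps $\Pol_m$ onto $\V_m$ for every $m\leq k$. Define the leading coefficient in this chart by
\[
T^m_E:\V_m\to\Hom_m,\qquad T^m_Eu:=[E^{-1}u]_m.
\]
This map is onto and has kernel $\V_{m-1}$. It will also be regarded as an isomorphism from $\V_m/\V_{m-1}$ to $\Hom_m$.

Call $(y,r)$ and $(y',r')$ \emph{adjacent} if $\frac12r\leq r'\leq2r$ and $|y-y'|\leq\frac12\min\{r,r'\}$.

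\begin{lemma}\label{transition}
Let $E$ and $E'$ be charts at adjacent pairs $(y,r)$ and $(y',r')$, with errors $\gamma,\gamma'\leq\gamma_*$. Then, for $p\in\Pol_k$, $m\leq k$ and $u\in\V_m$,
\begin{align}
|(E')^{-1}Ep-p|_{y,r}&\lesssim(\gamma+\gamma')|p|_{y,r},\label{trans1}\\
|T^m_{E'}u-T^m_Eu|&\lesssim(\gamma+\gamma')|T^m_Eu|.\label{trans2}
\end{align}
\end{lemma}

\begin{proof}
Let $b,b'$ be the coefficients of the charts, let $p':=(E')^{-1}Ep$, and let $\rho:=\frac12\min\{r,r'\}$. The cylinder $\C_\rho(y)$ lies in both $\C_r(y)$ and $\C_{r'}(y')$. Since $E'p'=Ep$, \eqref{polynomials} and \eqref{chart} give
\[
|p'-p|_{y,r}\lesssim\norm{(p')^{b'}-p^b}_{y,\rho}\lesssim\gamma|p|_{y,r}+\gamma'|p'|_{y,r}.
\]
For small $\gamma_*$ this yields \eqref{trans1}. For \eqref{trans2}, take $p:=(T^m_Eu)(\cdot-y)$, so that $|p|_{y,r}=r^m|T^m_Eu|$. Then $u-Ep\in\V_{m-1}$, and hence $T^m_{E'}u=[(E')^{-1}Ep]_m$. Now apply \eqref{trans1}.
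\end{proof}

\begin{lemma}\label{equivalence}
Let $E_j$ be charts at $(0,r_j)$ whose errors tend to zero. Let $m\leq k$, $u\in\V_m$ and $h\in\Hom_m$. Then $T^m_{E_j}u\to h$ if and only if $R^{-m}\norm{u-\bar h}_R\to0$.
\end{lemma}

\begin{proof}
By \eqref{trans2}, the first condition does not depend on the choice of charts. So they may be taken to be those of Proposition~\ref{spaces}(c), whose coefficients converge to $\ah$. Then $p_j:=E_j^{-1}u$ satisfies $\norm{u-\bar p_j}_{r_j}=o(1)|p_j|_{r_j}$. By \eqref{polynomials}, the second condition is therefore equivalent to
\[
r_j^{-m}|p_j-h|_{r_j}=|[p_j]_m-h|+s_j\to0,\qquad\text{where}\quad s_j:=r_j^{-m}|p_j-[p_j]_m|_{r_j}.
\]
It remains to see that $s_j\to0$ whenever $[p_j]_m$ is bounded. By \eqref{trans1}, $|p_{j+1}-p_j|_{r_j}=o(1)|p_j|_{r_j}$. Since $p_j-[p_j]_m$ has degree at most $m-1$,
\[
s_{j+1}\leq\tfrac12s_j+o(1)\big(s_j+|[p_j]_m|\big),
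\]
and the claim follows.
\end{proof}

\subsection{A stationary choice of charts}
Define
\[
\gamma_j(y):=2^{-j}+\inf\{\gamma:\ \text{there is a chart at}\ (y,r_j)\ \text{with error}\ \gamma\}.
\]
By Proposition~\ref{spaces}(c), almost surely
\begin{equation}\label{summable}
\sum_j\gamma_j(0)^2<\infty.
\end{equation}
If $|x-y|\leq2r_j$, then $\C_{r_j}(y)\subset\C_{r_{j+2}}(x)$. A chart at $(x,r_{j+2})$ is then also a chart at $(y,r_j)$, with its error multiplied by at most $C$. Hence
\begin{equation}\label{domination}
\gamma_j(y)\lesssim\gamma_{j+2}(x)\qquad\text{if}\ |x-y|\leq2r_j.
\end{equation}

Charts can be chosen measurably in $a$. Indeed, let $X$ be the separable Fr\'echet space of functions $u$ with $u,\nabla u\in L^2(\C_R)$ for all $R$. The set $\{(a,u):u\in\V_m(a)\}$ is defined by countably many measurable conditions on $\Omega\times X$. Almost all of its sections are finite-dimensional, and hence closed. On a complete probability space, a multifunction with measurable graph and nonempty closed values in a Polish space has a sequence of measurable selections that is dense in each value \cite[Theorem~III.30]{CV}. From these selections one extracts a measurable basis of $\V_k$ that contains a basis of each $\V_m$. In the definition of $\gamma_j(0)$ it suffices to consider maps with rational matrices in this basis, and a countable dense set of admissible coefficients. So $\gamma_j(0)$ is measurable, and there is a measurable choice of a chart $E_{0,j}$ at $(0,r_j)$ with error $\gamma_j(0)$. Fix a Borel set $\Omega_0$ of full measure on which these objects are Borel measurable, and on which the conclusion of Proposition~\ref{spaces} and the induction hypothesis hold.

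Write $\tau_ya:=a(\cdot+y,\cdot)$. The growth condition defining $\V_m$ does not depend on the center of the cylinders. So $u\mapsto u(\cdot+y,\cdot)$ maps $\V_m(a)$ onto $\V_m(\tau_ya)$. This translation preserves $\Lambda_{k-1}u$, because $R^{1-k}\norm{\bar h(\cdot+y,\cdot)-\bar h}_R\to0$ for $h\in\Hom_{k-1}$. Whenever $a$ and $\tau_ya$ belong to $\Omega_0$, let $E_{y,j}$ be the chart for $a$ at $(y,r_j)$ obtained by translating the chart $E_{0,j}$ of $\tau_ya$. It has error $\gamma_j(y)$. If $\gamma_j(y)\leq\gamma_*$, define
\[
T_{y,j}:=T^k_{E_{y,j}}\qquad\text{and}\qquad K_{y,j}:=\Lambda_{k-1}\big(T^{k-1}_{E_{y,j}}\big)^{-1}:\Hom_{k-1}\to\Hom_{k-1}.
\]
By construction, the values of $\gamma_j(y)$, $K_{y,j}$ and $T_{y,l}T_{y,j}^{-1}$ for the field $a$ are those of $\gamma_j(0)$, $K_{0,j}$ and $T_{0,l}T_{0,j}^{-1}$ for the field $\tau_ya$. By the induction hypothesis and Lemma~\ref{equivalence}, $\Lambda_{k-1}$ is the limit of $T^{k-1}_{E_{0,j}}$. So $K_{0,j}$ is measurable, and
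\begin{equation}\label{Klimit}
K_{0,j}\to I\quad\text{on}\ \Omega_0.
\end{equation}

It suffices to prove that, almost surely,
\begin{equation}\label{goal}
\Theta:=\lim_{j_0\to\infty}\ \sup_{j,l\geq j_0}|T_{0,l}T_{0,j}^{-1}-I|=0.
\end{equation}
Indeed, the maps $T_{0,j}$ then converge to an isomorphism $\Lambda_k$ from $\V_k/\V_{k-1}$ to $\Hom_k$, and Lemma~\ref{equivalence} gives the asserted asymptotics.

Let $\epsilon>0$ be small in terms of $d,N,\lambda,k$. For $j_0\geq0$, let $\Omega(j_0)$ be the set of $a\in\Omega_0$ such that
\begin{equation}\label{good}
\sum_{j\geq j_0}\gamma_j(0)^2\leq\epsilon^3\qquad\text{and}\qquad|K_{0,j}-I|\leq\epsilon\ \ \text{for all}\ j\geq j_0.
\end{equation}
By \eqref{summable} and \eqref{Klimit}, $\PP(\Omega(j_0))\to1$ as $j_0\to\infty$. For $J>j_0$ and $a\in\Omega_0$, set
\[
G:=\{y\in B_{r_J/100}:\tau_ya\in\Omega(j_0)\}.
\]
The next two subsections prove the following deterministic estimate, in which $C_1=C_1(d,N,\lambda,k)$:
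\begin{equation}\label{density}
\Big|\Big\{x\in G:\max_{j_0\leq j,l\leq J}|T_{x,l}T_{x,j}^{-1}-I|>C_1\epsilon\Big\}\Big|\lesssim\epsilon\,r_J^d.
\end{equation}
It may be assumed that $G$ is nonempty. All base points below belong to $G$, and all scale indices lie between $j_0$ and $J$ unless stated otherwise.

\subsection{The intrinsic derivative}
Fix $u\in\V_k$ and let $h_{y,j}:=T_{y,j}u$. For $x\in\R^d$, the function $u-E_{y,j}(h_{y,j}(\cdot-x))$ lies in the kernel of $T_{y,j}$, which is $\V_{k-1}$. So one can define
\[
\ell_{y,j}(x):=\Lambda_{k-1}\Big(u-E_{y,j}\big(h_{y,j}(\cdot-x)\big)\Big)\in\Hom_{k-1}.
\]
This plays the role of the derivative of order $k-1$ of $u$ at $x$, as seen from the chart $E_{y,j}$.

\begin{lemma}\label{affine}
The function $\ell_{y,j}$ is affine, with $\partial_i\ell_{y,j}=K_{y,j}\partial_ih_{y,j}$. If $(y,r_j)$ and $(y',r_{j'})$ are adjacent, then on $B_{r_j}(y)$,
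\begin{equation}\label{coherence}
r_j^{-1}|\ell_{y,j}-\ell_{y',j'}|+|\nabla\ell_{y,j}-\nabla\ell_{y',j'}|\lesssim\big(\gamma_j(y)+\gamma_{j'}(y')\big)|h_{y,j}|.
\end{equation}
\end{lemma}

\begin{proof}
Drop the indices, and use primes for the objects attached to $(y',r_{j'})$. For $p\in\Pol_{k-1}$ one has $\Lambda_{k-1}Ep=K[p]_{k-1}$. The polynomial $h-h(\cdot-x)$ lies in $\Pol_{k-1}$, and its part of degree $k-1$ is $x_i\partial_ih$. Hence
\[
\ell(x)-\ell(0)=\Lambda_{k-1}E\big(h-h(\cdot-x)\big)=x_iK\partial_ih.
\]

Let $x\in B_r(y)$. Then $\ell(x)-\ell'(x)=\Lambda_{k-1}v$, where $v:=E'(h'(\cdot-x))-E(h(\cdot-x))\in\V_{k-1}$. Moreover,
\[
(E')^{-1}v=(h'-h)(\cdot-x)-\big((E')^{-1}E-I\big)\big(h(\cdot-x)\big).
\]
By Lemma~\ref{transition}, $|(E')^{-1}v|_{y,r}\lesssim(\gamma+\gamma')r^k|h|$. Since $(E')^{-1}v\in\Pol_{k-1}$, and $|K'|\leq2$ by \eqref{good},
\[
|\Lambda_{k-1}v|=\big|K'[(E')^{-1}v]_{k-1}\big|\lesssim r^{1-k}|(E')^{-1}v|_{y,r}\lesssim(\gamma+\gamma')r|h|.
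\]
The bound on the gradient follows because $\ell-\ell'$ is affine.
\end{proof}

\subsection{The stopping argument}
Let $Y_j$ be a maximal subset of $G$ whose points have mutual distance at least $r_j/20$. The set $Y_J$ consists of a single point $y_*$. Choose smooth functions $\eta_{y,j}\geq0$, for $y\in Y_j$, such that
\[
\supp\eta_{y,j}\subset B_{r_j/8}(y),\qquad|\nabla^n\eta_{y,j}|\lesssim r_j^{-n}\ \ \text{for}\ n\leq2,\qquad\sum_{y\in Y_j}\eta_{y,j}=1\ \ \text{near}\ G.
\]
For each $j$, the balls $B_{r_j}(y)$ with $y\in Y_j$ have bounded overlap. If the supports of $\eta_{y,j}$ and $\eta_{y',j+1}$ meet, then $(y,r_j)$ and $(y',r_{j+1})$ are adjacent.

\textbf{Step 1.} The errors satisfy the packing estimate
\begin{equation}\label{packing}
\sum_{j=j_0}^J\sum_{y\in Y_j}r_j^d\,\gamma_j(y)^2\lesssim\epsilon^3r_J^d.
\end{equation}
Indeed, the left side is a constant multiple of the integral over $z\in B_{2r_J}$ of
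\[
\sum_{j=j_0}^J\ \sum_{y\in Y_j\cap B_{r_j}(z)}\gamma_j(y)^2.
\]
Fix $z$ for which this sum is not empty. Let $l$ be the smallest index for which $Y_l\cap B_{r_l}(z)$ contains a point $x$. Every pair $(y,j)$ in the sum has $j\geq l$, and hence $|x-y|\leq2r_j$. By \eqref{domination} and the bounded overlap, the sum is at most $C\sum_{j\geq j_0}\gamma_{j+2}(x)^2$. Since $x\in G$, this is at most $C\epsilon^3$ by \eqref{good}.

\textbf{Step 2.} Fix $h_*\in\Hom_k$ with $|h_*|=1$, and apply the previous subsection to $u:=E_{y_*,J}h_*$. Then $h_{y_*,J}=h_*$. For $j_0\leq j<J$, define
\[
g_j:=\sum_{y\in Y_j}\ \sum_{\substack{y'\in Y_{j+1}\\|h_{y',j+1}|\leq3}}\eta_{y,j}\,\eta_{y',j+1}\big(\ell_{y,j}-\ell_{y',j+1}\big).
\]
In each nonzero term the two charts are adjacent, so $|h_{y,j}|\lesssim1$ by \eqref{trans2}. By \eqref{coherence} and the bounded overlap,
\[
r_j^{-2}\norm{g_j}_{L^2}^2+\norm{\nabla g_j}_{L^2}^2+r_j^2\norm{\nabla^2g_j}_{L^2}^2\lesssim\sum_{y\in Y_j}r_j^d\gamma_j(y)^2+\sum_{y'\in Y_{j+1}}r_{j+1}^d\gamma_{j+1}(y')^2.
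\]
Let $\Sigma_n:=\sum_{j=n}^{J-1}\nabla g_j$. Apply Lemma~\ref{maximal} to each component. Together with \eqref{packing} and Chebyshev's inequality, it gives
\begin{equation}\label{exceptional}
\Big|\Big\{\max_{j_0\leq n<J}|\Sigma_n|>\epsilon\Big\}\Big|\lesssim\epsilon^{-2}\epsilon^3r_J^d=\epsilon\,r_J^d.
\end{equation}

\textbf{Step 3.} Let $x\in G$ lie outside the set in \eqref{exceptional}. It is claimed that
\begin{equation}\label{stable}
|h_{x,n}-h_*|\leq C_2\epsilon\qquad\text{for}\ j_0\leq n\leq J,
\end{equation}
where $C_2=C_2(d,N,\lambda,k)$. For $n=J$ this follows from \eqref{trans2}, since all errors are at most $\epsilon^{3/2}$.

Let $n<J$, and suppose that \eqref{stable} holds for all larger indices. If $C_2\epsilon\leq1$, then $|h_{x,j}|\leq2$ for $n<j\leq J$. By \eqref{trans2}, it follows that $|h_{x,n}|\leq3$, and that $|h_{y',j}|\leq3$ whenever $n<j\leq J$, $y'\in Y_j$ and $x\in\supp\eta_{y',j}$. So for $n\leq j<J$, the restriction in the definition of $g_j$ has no effect near $x$. With $\Xi_j:=\sum_{y\in Y_j}\eta_{y,j}\ell_{y,j}$, this means that $g_j=\Xi_j-\Xi_{j+1}$ near $x$. Since $\Xi_J=\ell_{y_*,J}$ near $x$, the sum telescopes, and
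\[
|\nabla\Xi_n(x)-\nabla\ell_{y_*,J}|=|\Sigma_n(x)|\leq\epsilon.
\]
On the other hand, $\Xi_n-\ell_{x,n}=\sum_{y\in Y_n}\eta_{y,n}(\ell_{y,n}-\ell_{x,n})$ near $x$. So \eqref{coherence} gives
\[
|\nabla\Xi_n(x)-\nabla\ell_{x,n}|\lesssim\epsilon^{\frac32}.
\]
By Lemma~\ref{affine}, these two bounds imply $|K_{x,n}\partial_ih_{x,n}-K_{y_*,J}\partial_ih_*|\lesssim\epsilon$ for each $i$. By \eqref{good}, both maps $K$ are within $\epsilon$ of the identity. Hence $|\partial_i(h_{x,n}-h_*)|\lesssim\epsilon$ for each $i$. A homogeneous polynomial of degree $k\geq1$ is controlled by its gradient, so $|h_{x,n}-h_*|\lesssim\epsilon$. The constant obtained here does not involve $C_2$. Taking $C_2$ larger than this constant, and then $\epsilon\leq C_2^{-1}$, closes the induction.

Now let $h_*$ run through a fixed basis of $\Hom_k$, and recall that $h_{x,j}=T_{x,j}T_{y_*,J}^{-1}h_*$. By \eqref{exceptional} and \eqref{stable}, for all $x\in G$ outside a set of measure at most $C\epsilon r_J^d$,
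\[
\max_{j_0\leq j\leq J}|T_{x,j}T_{y_*,J}^{-1}-I|\lesssim\epsilon.
\]
Since $T_{x,l}T_{x,j}^{-1}=(T_{x,l}T_{y_*,J}^{-1})(T_{x,j}T_{y_*,J}^{-1})^{-1}$, this proves \eqref{density}.

\subsection{Transference to the origin}
Consider the event
\[
\mathcal B(j_0,J):=\Omega(j_0)\cap\Big\{\max_{j_0\leq j,l\leq J}|T_{0,l}T_{0,j}^{-1}-I|>C_1\epsilon\Big\}.
\]
The set in \eqref{density} is $\{x\in B_{r_J/100}:\tau_xa\in\mathcal B(j_0,J)\}$. By stationarity and Fubini's theorem, its expected measure is $|B_{r_J/100}|\,\PP(\mathcal B(j_0,J))$. Therefore
\[
\PP(\mathcal B(j_0,J))\lesssim\epsilon,
\]
uniformly in $j_0$ and $J$. These events increase with $J$, and their union contains $\Omega(j_0)\cap\{\Theta>C_1\epsilon\}$. Letting $J\to\infty$ and then $j_0\to\infty$ gives $\PP(\Theta>C_1\epsilon)\lesssim\epsilon$. Since $\epsilon$ is arbitrarily small, \eqref{goal} holds almost surely. This completes the induction on $k$, and the proof of Proposition~\ref{convergence}.

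\section{The proof of Lemma \ref{maximal}}\label{s_maximal}

Let $\Sigma:=\sum_j\nabla g_j$ and $\Sigma_n:=\sum_{j\geq n}\nabla g_j$. For $l\leq j$, an integration by parts gives
\[
\Big|\int\nabla g_l\cdot\nabla g_j\Big|\leq\norm{g_l}_{L^2}\norm{\Delta g_j}_{L^2}\lesssim2^{l-j}\kappa_l\kappa_j.
\]
Hence $\norm{\Sigma}_{L^2}^2\lesssim\sum_j\kappa_j^2$. Let $\rho_n$ be a standard mollifier on scale $2^n$. Then
\[
\Sigma_n-\rho_n*\Sigma=\sum_{j\geq n}(\nabla g_j-\rho_n*\nabla g_j)-\sum_{j<n}\nabla\rho_n*g_j.
\]
In $L^2$, the terms of the first sum are bounded by $C2^n\norm{\nabla^2g_j}_{L^2}$, and those of the second by $C2^{-n}\norm{g_j}_{L^2}$. So $\norm{\Sigma_n-\rho_n*\Sigma}_{L^2}\lesssim\sum_j2^{-|j-n|}\kappa_j$, and Young's convolution inequality gives
\[
\sum_n\norm{\Sigma_n-\rho_n*\Sigma}_{L^2}^2\lesssim\sum_j\kappa_j^2.
\]
Finally, if $\mathcal M$ denotes the Hardy--Littlewood maximal operator, then pointwise
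\[
\sup_n|\Sigma_n|^2\lesssim(\mathcal M\Sigma)^2+\sum_n|\Sigma_n-\rho_n*\Sigma|^2.
\]
The lemma follows because $\mathcal M$ is bounded on $L^2$.

\end{document}
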